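\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{reduction}{Reduction}
\renewcommand{\thereduction}{\Roman{reduction}}
\numberwithin{equation}{section}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Span}{\operatorname{span}_R}

\begin{document}

\begin{center}
\LARGE\textbf{Products of three conjugacy classes in finite classical groups: the sharp threshold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\textbf{Abstract.} Let $G$ be a finite simple classical group of large dimension over any finite field. We prove that any three conjugacy classes of size at least $|G|^{3/4+\varepsilon}$ have product $G$, and that the exponent $3/4$ is optimal in every family.

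The result comes from an existence theorem for the Deligne--Simpson problem in finite linear, unitary, symplectic and orthogonal groups, valid in every characteristic. We first solve the equation $y_1y_2y_3=1$ up to an error of small rank, and then show that such an error can be removed.
\end{quote}

\section{Introduction}

Answering a question of Garonzi and Mar\'oti \cite{GM21} on alternating groups, Dona completed the proof of the following theorem. The case of Lie type is due to Mar\'oti and Pyber \cite{MP21}; see also \cite{LST24}.

\begin{theorem}[\cite{Don25}, Thm.~1.3]\label{th:old}
For some $\delta>0$, any three normal subsets of size at least $|G|^{1-\delta}$ in a non-abelian finite simple group $G$ have product $G$.
\end{theorem}

The proofs work for a small unspecified $\delta$, and do not tell us where the phenomenon really begins. We find the threshold for all classical groups of large dimension.

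\begin{theorem}\label{th:main}
For every $\varepsilon>0$ there is $n_0$ such that the following holds for every finite simple classical group $G$ of dimension $n\geq n_0$.
\begin{enumerate}[(a)]
\item If $S_1,S_2,S_3$ are normal subsets with $|S_i|\geq|G|^{3/4+\varepsilon}$, then $S_1S_2S_3=G$.
\item There are conjugacy classes with $|C_i|\geq|G|^{3/4-\varepsilon}$ and $C_1C_2C_3\neq G$.
\end{enumerate}
\end{theorem}

In particular $C_1C_2\supseteq C_3$ for any three classes above the threshold. Since $n_0$ does not depend on the field, the result passes to algebraic groups.

\begin{theorem}\label{th:alg}
Let $G$ be $\mathrm{SL}_n$, $\mathrm{Sp}_n$ or $\mathrm{SO}_n$ over an algebraically closed field, with $n$ large in terms of $\varepsilon>0$. Any three conjugacy classes of dimension at least $(\frac34+\varepsilon)\dim G$ have product $G$.
\end{theorem}

Both statements follow from a criterion in terms of Jordan forms. For an invertible $n\times n$ matrix $g$, let $c_{\lambda,j}(g)$ be the number of its Jordan blocks, over the algebraic closure, with eigenvalue $\lambda$ and size at least $j$. In decreasing order these numbers form a partition $c_1(g)\geq c_2(g)\geq\ldots$ of $n$. Put
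\[\rho_\ell(g):=n-c_1(g)-\ldots-c_\ell(g),\]
the least rank of $p(g)$ for a nonzero polynomial $p$ of degree at most $\ell$ over the algebraic closure.

A \textit{type} is a vector $(n;c^1,c^2,c^3)$ in which the $c^i$ are partitions of $n$, so every triple of matrices has a type. \textit{Katz's algorithm} computes $d=c^1_1+c^2_1+c^3_1-n$; if $d>0$, it subtracts $d$ from $n,c^1_1,c^2_1,c^3_1$, reorders the parts and starts again. We call a type \textit{admissible} if the algorithm reaches $d\leq0$ without producing a negative entry. We call it \textit{$\varepsilon$-admissible} if all types that differ from it by at most $\varepsilon n$ in every entry are admissible.

\begin{theorem}\label{th:main2}
For every $\varepsilon>0$ there is $n_0$ with the following property. Let $\Omega$ be one of $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\Omega_n(q)$, $\Omega^\pm_n(q)$ with $n\geq n_0$. If $y_1,y_2,y_3\in\Omega$ have $\varepsilon$-admissible type and $\rho_4(y_i)\geq\varepsilon n$ for all $i$, then $1\in y_1^\Omega y_2^\Omega y_3^\Omega$.
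\end{theorem}

\subsection{Relation to previous literature}

\textit{Large classes.} For classical groups, Theorem~\ref{th:old} and its mixing version \cite{FM25} rest on the character bounds of Guralnick, Larsen and Tiep \cite{GLT24}. Two classes are not enough to cover $G\setminus\{1\}$ for any exponent below $1$: see \cite{She26}, and contrast the theorem on squares of classes of $\mathrm{Alt}(n)$ in \cite{KLMS26}.
\smallskip

\textit{The Deligne--Simpson problem.} This problem asks which conjugacy classes of $\GL_n(\mathbb C)$ contain an irreducible tuple with product $1$. Katz \cite{Kat96} solved the rigid case and Kostov \cite{Kos04} the case of generic eigenvalues. The general solution is due to Crawley-Boevey and Shaw \cite{CBS06}, Crawley-Boevey and Hubery \cite{CBH25}, and Shu \cite{Shu25}. Theorem~\ref{th:main2} does not ask for irreducibility. On the other hand, its matrices have entries in a given finite field, however small, and preserve a given form.
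\smallskip

\textit{Borrowed ideas.} As in \cite{Don25}, we shrink the problem and then undo the shrinking on a solution. We use Katz's middle convolution in the form given by Dettweiler and Reiter \cite{DR00}. Conjugating inside unipotent radicals is familiar from \cite{EG98}, and encoding an isometry by a form on its residual space goes back to Wall \cite{Wal63}. We also use the distance argument for Gabidulin codes \cite{Gab85} and a linear version of Rokhlin towers. Lemma~\ref{le:hull} is modelled on Dyer's description of imaginary cones \cite{Dye12}.

\subsection{Remarks on tightness and scope}

\textit{Tightness.} Below the exponent $\frac34$, two of the elements can have fixed spaces of dimension more than $\frac n2$, and this obstructs covering. Admissibility is also the natural condition: for generic eigenvalues over $\mathbb C$ it is necessary outside the rigid case \cite{Kos04}. The condition on $\rho_4$ is required by our method, and is automatic above the threshold.
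\smallskip

\textit{Characters.} Theorem~\ref{th:main} cannot be proved by showing that the trivial character dominates the Frobenius sum. In $\mathrm{SL}_n(2)$ there are classes of size $|G|^{1-\gamma^2+o(1)}$ with fixed spaces of dimension $\gamma n$. For three of them, the character $2^{\dim\ker(g-1)}-2$ contributes about $2^{(3\gamma-1)n}$. So domination already fails below the exponent $\frac89$.
\smallskip

\textit{Scope.} We do not compute $n_0$, and we prove nothing about alternating groups or groups of bounded rank.

\subsection{Spirit of the proof of Thm.~\ref{th:main2}}

Suppose that $y_3,y_2,y_1$ carry three totally singular subspaces around a triangle, $A_0\to A_2\to A_1\to A_0$. If the subspaces are well placed, projection identifies the spaces $A_i^\perp/A_i$ in pairs. The $y_i$ then induce isometries $g_i$ of a smaller space.

The three identifications need not be compatible. By tilting $A_2$ we can make their composite a prescribed unipotent element of small rank, without changing the classes of the $g_i$. This element is inserted into $g_1g_2g_3$, and a bounded number of such insertions cancels any error of small rank. The price is a new error in a unipotent radical, which Lemma~\ref{le:radical} removes exactly.

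It is thus enough to solve the equation approximately (\S\ref{se:re1}). Approximate solutions are insensitive to the form (\S\ref{se:re2}) and to the field (\S\ref{se:re3}), and can be assembled from rigid triples (\S\ref{se:sol}).

\section{Preliminaries}

All implied constants are independent of $q$, and $o(1)$ refers to $n\to\infty$. Put $z(g)=n^{-2}\sum_ac_a(g)^2$.

\begin{proposition}\label{pr:size}
A group $\Omega$ as in Theorem~\ref{th:main2} has $|\Omega|^{o(1)}$ conjugacy classes, and $|y^\Omega|=|\Omega|^{1-z(y)+o(1)}$ for all $y\in\Omega$.
\end{proposition}

\begin{proof}
See \cite{FG12} for the number of classes, and \cite{Wal63} and \cite[Chs.~3--7]{LS12} for the centralizers.
\end{proof}

\begin{proposition}[\cite{Sil88,Zab91}]\label{pr:rank}
Let $g,h\in\GL_n(F)$, where $F$ is any field. Some conjugate $g'$ of $g$ has $\rk(g'-h)\leq e$ if and only if $|c_{\lambda,j}(g)-c_{\lambda,j}(h)|\leq e$ for all $\lambda,j$.
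\end{proposition}

The references phrase this condition as interlacing of the invariant factors.

Let $\mathcal Z$ be the group of vectors $\beta=(n;c^1,c^2,c^3)$ with $n\in\mathbb Z$ and with each $c^i=(c^i_a)_{a\geq1}$ a finitely supported sequence of integers. Put $d(\beta)=c^1_1+c^2_1+c^3_1-n$, and let $r$ be the involution that subtracts $d(\beta)$ from $n,c^1_1,c^2_1,c^3_1$. Let $W$ be the group generated by $r$ and the finitary permutations of each sequence. It preserves the three numbers $n-\sum_ac^i_a$ and the pairing
\[(j;b^1,b^2,b^3)\cdot(n;c^1,c^2,c^3)=jn-\sum_{i,a}b^i_ac^i_a.\]
Let $\mathcal R$ be the $W$-orbit of $(1;0,0,0)$. For $\beta\in\mathcal R$ we set $c^i_0=1$, so that $\sum_{a\geq0}c^i_a=n$.

\begin{proposition}\label{pr:katz}
Every $\beta\in\mathcal R$ has nonnegative entries. Let $k$ be an algebraically closed field, and let $\lambda_{ia}\in k^\times$ $(a\geq0)$ satisfy $\prod\lambda_{ia}^{c^i_a}=1$. Then there are $h_i\in\GL_n(k)$ with $h_1h_2h_3=1$ such that:
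\begin{enumerate}[(a)]
\item $h_i$ preserves a flag with successive quotients of dimensions $c^i_0,c^i_1,\ldots$, on which it acts by the scalars $\lambda_{i0},\lambda_{i1},\ldots$;
\item $k^n$ is generated under $\langle h_1,h_2\rangle$ by a $\lambda_{10}$-eigenvector of $h_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal O=k[t]_{(t)}$. Consider finitely supported integer families $(e^i_a)_{a\geq0}$ with $\sum_ae^i_a$ independent of $i$. Call a family of units $\xi_{ia}\in\mathcal O^\times$ \textit{generic for $\beta$} if $\prod\xi_{ia}^{e^i_a}=1$ holds exactly when $(e^i_a)$ is a multiple of $(c^i_a)$. We claim that for generic $\xi$ there is an irreducible triple of diagonalizable matrices over $k(t)$, with product $1$ and eigenvalues $\xi_{ia}$ of multiplicity $c^i_a$, that preserves an $\mathcal O$-lattice.

The claim is clear for $(1;0,0,0)$ and is preserved by permutations. To pass from $\beta$ to $r\beta$, rescale so that $\xi_{11}=\xi_{21}=1$, put $\kappa=\xi_{31}\neq1$, and let $(x_1,x_2,x_3)$ be a triple for $\beta$. Its middle convolution is the quotient of the pair
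\[\begin{pmatrix}\kappa x_1&x_2-1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\kappa(x_1-1)&\kappa x_2\end{pmatrix}\]
by the sum of $\ker(x_1-1)\oplus\ker(x_2-1)$ and the common fixed space. It visibly preserves a lattice. By \cite{DR00} (see also \cite[\S2]{DR03}) it is irreducible, and completes to a diagonalizable triple with multiplicities $r\beta$. The new eigenvalues are $(1,1,\kappa^{-1})$ for $a=1$ and $(\kappa\xi_{1a},\kappa\xi_{2a},\kappa^{-1}\xi_{3a})$ for $a\neq1$. This substitution is an involution exchanging the generic families for $\beta$ and $r\beta$, which proves the claim.

Now take $\xi_{ia}=\lambda_{ia}(1+\theta_{ia}t)$ with distinct $\theta_{ia}\in k^\times$ for $(i,a)\neq(3,0)$, and define $\xi_{30}$ by $\prod\xi_{ia}^{c^i_a}=1$. This family is generic; in particular the entries of $\beta$ are dimensions, hence nonnegative. A $\xi_{10}$-eigenvector of the first matrix generates an invariant lattice, of full rank by irreducibility. Reducing it modulo $t$ gives the $h_i$.
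\end{proof}

\begin{lemma}\label{le:ball}
A type $\alpha=(n;c^1,c^2,c^3)$ with $\|c^i\|_2\leq\frac n2$ for all $i$ is admissible.
\end{lemma}

\begin{proof}
Each step of the algorithm lowers $n$, so it suffices to show that no $w\alpha$ with $w\in W$ has a negative part. Every part of $w\alpha$ has the form $\gamma\cdot\alpha$, where $\gamma=(j;b^1,b^2,b^3)$ is in the orbit of a vector whose only nonzero entry is a part equal to $-1$. Hence $\sum_i\|b^i\|_2^2=j^2+1$, and the sums of the three sequences are $j,j,j-1$ in some order. Moreover $j=\gamma\cdot(1;0,0,0)\geq0$, because it is an entry of a vector in $\mathcal R$.

If $j=0$, then $\gamma\cdot\alpha$ is a part of $\alpha$. If $j=1$, two of the $b^i$ are unit vectors and the third is zero. If $j\geq2$, then $\sum_i\|b^i\|_2\leq\sqrt{3(j^2+1)}\leq2j$. In the last two cases $\gamma\cdot\alpha\geq jn-\frac n2\sum_i\|b^i\|_2\geq0$.
\end{proof}

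\section{Proof that Thm.~\ref{th:main2} implies Thms.~\ref{th:main}--\ref{th:alg}}

\begin{proof}[Proof of Thm.~\ref{th:main}]
Write $G=\Omega/Z(\Omega)$.

(a) Replace the $S_i$ by their preimages, and fix $g\in\Omega$. By Proposition~\ref{pr:size}, the normal sets $S_1$, $S_2$ and $S_3(g^{-1})^\Omega$ contain elements $y_1,y_2,y_3$ respectively with $z(y_i)\leq\frac14-\frac\varepsilon2$. Cauchy--Schwarz gives $\rho_4(y_i)\geq n-2n\sqrt{z(y_i)}\geq\varepsilon n$, and Lemma~\ref{le:ball} shows that the type is $\frac{\varepsilon}{10}$-admissible. By Theorem~\ref{th:main2} we have $1\in S_1S_2S_3(g^{-1})^\Omega$, so $g\in S_1S_2S_3$.

(b) By Proposition~\ref{pr:size} there is $y_3$ with $z(y_3)=o(1)$, and its eigenspaces have dimension $o(n)$. Let $y_1=y_2$ be the identity on a nondegenerate subspace (any direct summand, for $\mathrm{SL}_n$) of dimension $(\frac12+\eta)n+O(1)$, and an element with $z=o(1)$ on the complement. For $\eta>0$ small, all three classes have size at least $|G|^{3/4-\varepsilon}$. Every element of $y_1^\Omega y_2^\Omega$ fixes a space of dimension at least $2\eta n-O(1)$, so it is not a scalar multiple of a conjugate of $y_3^{-1}$.
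\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:alg}]
Over $\overline{\F}_p$, a target element and three class representatives lie in a common finite group $\Omega$. Class dimensions are $(1-z+o(1))\dim G$, so the proof of Theorem~\ref{th:main}(a) applies. For fixed $n$ the assertion is first-order, so it holds over all algebraically closed fields.
\end{proof}

\section{Notation and tools}

From now on we prove Theorem~\ref{th:main2}. A hypothesis $a\gg b$ means that $a\geq Cb$ for a sufficiently large absolute constant $C$.

\subsection{Forms}

Let $F=\F_q$ and $k=\overline F$. Let $K$ be $F$, $\F_{q^2}$ or $F\times F$, with the nontrivial involution in the last two cases, and with trace $\Tr:K\to F$. The space $V=K^n$ carries a form, linear in the first variable, with $\langle w,v\rangle=\iota\overline{\langle v,w\rangle}$. There are three cases:
\begin{itemize}
\item $K=F$, $\iota=1$, and the form is the polar form of a nondegenerate quadratic form $Q$;
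\item $K=F$, $\iota=-1$, $q$ is odd, and the form is symplectic (here there is no $Q$);
\item $K\neq F$, $\iota=1$, the form is nondegenerate, and $Q(v)=\langle v,v\rangle$.
\end{itemize}
Let $I(V)$ be the isometry group and $\Omega=\Omega(V)$ its subgroup from Theorem~\ref{th:main2}. Subspaces are free $K$-submodules. If $K=F\times F$, then $V$ is the sum of a vector space and its dual, and $I(V)=\GL_n(q)$; ranks and Jordan forms then refer to the first summand.

For $q$ even we regard $\mathrm{Sp}_{n}(q)$ as $\Omega_{n+1}(q)$, which changes each $c_{\lambda,j}$ by at most $1$. The polar form then has a radical of dimension $1$, and ``independent'' always means independent modulo the radical. Witt's extension theorem holds for subspaces that meet the radical trivially. Every coset of $\Omega$ in $I(V)$ contains an element $g$ with $\rk(g-1)=O(1)$, and Witt extensions from subspaces of dimension at most $n/4$ can be chosen in $\Omega$ when $n$ is large.

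\begin{lemma}\label{le:moments}
Let $y\in I(V)$. Let $E$ be a $K$-space of dimension $N$ with a possibly degenerate form of the same kind as $V$, and with sesquilinear forms $\beta_1,\ldots,\beta_\ell$. If $\rho_{2\ell}(y)\gg\ell N$, then $E$ embeds isometrically in $V$ so that $E,yE,\ldots,y^\ell E$ are independent and $\langle e,y^je'\rangle=\beta_j(e,e')$ for $1\leq j\leq\ell$.
\end{lemma}

\begin{proof}
Put $\rho=\rho_{2\ell}(y)$. We choose the images $v_1,\ldots,v_N$ of a basis in turn, keeping all the $y^jv_i$ with $|j|\leq\ell$ independent. The conditions linking the next vector $v$ to the earlier ones define a nonempty affine subspace $X$ of codimension $O(\ell N)$.

It remains to prescribe $Q(v)$ and the $\langle v,y^jv\rangle$, that is, at most $2\ell+1$ quadratic forms over $F$. A nontrivial combination of them has polar form $\Tr\langle v,y^{-\ell}p(y)w\rangle$ with $p\neq0$ of degree at most $2\ell$, so its rank on $X$ is at least $\rho-O(\ell N)$. By the usual bound for Gauss sums, the solutions have density at least $\frac12q^{-2\ell-1}$ in $X$.

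Independence fails only if $p(y)v$ lies in a given space of dimension $O(\ell N)$, for one of at most $q^{4\ell+2}$ nonzero polynomials $p$. Such $v$ have density at most $q^{-\rho+O(\ell N)}$ in $X$, which is smaller.
\end{proof}

We view $V$ as a $K[t]$-module through $y$.

\begin{lemma}\label{le:singular}
Let $M\subseteq V$ be a submodule isomorphic to $(K[t]/f)^N$, with $f$ monic of degree $d$. If $N\gg dN'$, then $M$ has a totally singular direct summand isomorphic to $(K[t]/f)^{N'}$.
\end{lemma}

\begin{proof}
In the $F$-span of a basis of $M$, choose $F$-independent $v_1,\ldots,v_{N'}$ in turn, with $Q(v_i)=0$ and $\langle v_i,y^jv_{i'}\rangle=0$ for $i'\leq i$ and $0\leq j<d$. Each step imposes $O(dN')$ homogeneous equations of degree at most $2$ on a complement of the earlier vectors, so Chevalley--Warning applies.
\end{proof}

\subsection{Unipotent elements}

For $a,v\in V$ define the operator $a\wedge v:x\mapsto\langle x,v\rangle a-\iota\langle x,a\rangle v$. For subspaces $A,A'$, let $A\wedge A'$ be the additive span of such operators.

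Let $V=V_0\perp B$ with $B$ hyperbolic, and let $A$ be a \textit{Lagrangian} of $B$, that is, a totally singular subspace of half the dimension. We identify $A^\perp/A$ with $V_0$. The isometries acting trivially on $A$ and on $A^\perp/A$ form a group $U(A)\leq\Omega$. It has the central subgroup $Z(A)=1+A\wedge A$, which we identify with $A\wedge A$. The quotient is $A\wedge V_0$, and commutators are given by
\begin{equation}\label{eq:comm}
[a\wedge v,\,b\wedge w]=-\iota\,(\langle w,v\rangle a)\wedge b.
\end{equation}
For $D\subseteq A$, choose a totally singular $D^*\subseteq B$ dual to $D$, and let $U(D)$ and $Z(D)$ be the corresponding groups for $V_0\perp(D\oplus D^*)$. They lie in $U(A')$ for every Lagrangian $A'\supseteq D$ of $B$.

If $y\in I(V)$ maps $A$ to another Lagrangian $A'$ of $B$, it induces some $g\in I(V_0)$. Conjugation by $y$ then maps $U(A)$ to $U(A')$, by $a\wedge v\mapsto ya\wedge gv$ and $a\wedge b\mapsto ya\wedge yb$.

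A \textit{Siegel element of size $m$} is an element $1+\sum_{i=1}^ma_i\wedge b_i$, where all the $a_i,b_i$ lie in one totally singular subspace. They need not be independent.

\begin{lemma}\label{le:siegel}
There is an absolute constant $N_0$ such that, if $n\gg m\gg1$, every $x\in\Omega$ with $\rk(x-1)\leq m/3$ is a product of $N_0$ Siegel elements of size $m$.
\end{lemma}

\begin{proof}
We have $x\in\Omega(S)$ for a nondegenerate subspace $S$ of dimension $m$ or $m+1$. The Siegel elements of size $m$ in $\Omega(S)$ form a normal, inverse-closed set $\mathcal S\ni1$. It contains some $w$ with $\rk(w-1)\geq m/3$, so $|\mathcal S|\geq|\Omega(S)|^{1/3}$ by Proposition~\ref{pr:size}.

By \cite[Thm.~1.1]{LS01}, a normal subset $X$ of a finite simple group $H$, with $|X|>1$, covers $H$ in $O(\log|H|/\log|X|)$ steps. So a bounded power of $\mathcal S$ covers $\Omega(S)$ modulo its centre, and a further bounded power contains all commutators. Finally, every element of a finite quasisimple group is a product of two commutators \cite{LOST11}.
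\end{proof}

\section{Reduction I: allowing an error of small rank}\label{se:re1}

\begin{reduction}\label{re:1}
Let $\varepsilon,\delta>0$, and let $n$ be large in terms of them. For $g_1,g_2,g_3\in I(V)$ of $\varepsilon$-admissible type, find $I(V)$-conjugates with $\rk(g_1'g_2'g_3'-1)\leq\delta n$.
\end{reduction}

To show that this is enough, let $y_1,y_2,y_3\in I(V)$, and let $m$ be a multiple of $1680$ with
\begin{equation}\label{eq:m}
m\gg\log n,\qquad\rho_4(y_i)\gg m\quad(i=1,2,3).
\end{equation}
Put $L=\F_{q^m}$ and $R=K\otimes_FL$, with the involution acting trivially on $L$. Every monic polynomial over $K$ of degree at most $8$ splits over $R$.

\subsection{The triangle}

We construct a totally singular subspace $A_1$ with the structure of a free $R$-module, two submodules $D,D'$, and an $R$-isomorphism $\psi:D'\to D$. An \textit{$\ell$-tower} is a copy of $E=R^2$ given by Lemma~\ref{le:moments} for $y_1$, with $E$ totally singular, $\beta_j=0$ for $j<\ell$, and $\beta_\ell(e,e')=\Tr_{R/K}(e_1\overline{e'_1}+e_2\overline{e'_2})$. We transport the $R$-structure to each $y_1^jE$ with $j\leq\ell$.
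\smallskip

\textit{Case 1: $\rho_8(y_1)\gg m$.} Take a $4$-tower $E$ with standard basis $a^1_0,a^2_0$, and put $a^\nu_j=y_1^ja^\nu_0$. With $\nu=1,2$, define
\[A_1=\Span(a^\nu_0,a^\nu_1,a^\nu_2,a^\nu_3),\quad D'=\Span(a^\nu_0,a^\nu_3),\quad D=\Span(a^\nu_1+a^\nu_3,a^\nu_2).\]
Choose $\psi$ arbitrarily.
\smallskip

\textit{Case 2: $\rho_8(y_1)=O(m)$.} In terms of the invariant factors $f_i$ of $y_1$ we have $\rho_\ell=\sum_i\max(\deg f_i-\ell,0)$. So at least $\frac14\rho_4-O(m)$ of them have degree between $5$ and $8$, and these take at most four values. For one such value $f$, Lemma~\ref{le:singular} gives a totally singular submodule $(K[t]/f)^{8m}\cong(R[t]/f)^8$. Inside it take $M\cong(R[t]/f')^8$, where $f'$ is a monic divisor of $f$ of degree $5$. It has an $R$-basis $a^\nu_j=y_1^ja^\nu_0$ with $1\leq\nu\leq8$ and $0\leq j\leq4$.

Take a $2$-tower in $M^\perp/M$ and lift it to $E\subseteq M^\perp$. Call its standard basis $b^7_0,b^8_0$, and put $b^\mu_j=y_1^jb^\mu_0$. Let $A_1=M\oplus E\oplus y_1E$. Bases of $D'$ and $D$ are as follows, with upper indices omitted:
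\[\begin{array}{c|c|c}
\text{upper index}&D'&D\\\hline
1,\ldots,6&a_0,\ a_3&a_2,\ \ a_0+a_1,\ \ a_3+a_4\\
7,8&a_0,\ a_3,\ a_2,\ b_0,\ b_1&a_2+a_4+b_1,\ \ a_0+a_1
\end{array}\]
Both have rank $22$. For each upper index, let $\psi$ send the first two listed vectors of $D'$ to the first two of $D$, in order. Let it match the remaining six basis vectors arbitrarily.
\smallskip

In both cases put $A_0=y_1A_1$ and $D_1=A_0\cap A_1$. Inspection of the bases gives
\begin{equation}\label{eq:compl}
D\subseteq D_1,\qquad A_1=D\oplus D',\qquad A_0=D\oplus y_1D'.
\end{equation}
For $i=0,1$ we have $A_i=D_1\oplus F_i$, where $F_1=E$ and $F_0=y_1^\ell E$ are the two ends of the tower. Choose a totally singular $D_1^*$, dual to $D_1$ and orthogonal to $F_0+F_1$, and give it the dual $R$-structure. Put
\[B=D_1\oplus D_1^*\oplus F_0\oplus F_1,\qquad V_0=B^\perp.\]
Then $\dim B\leq88m$, and $L$ acts on $B$ by self-adjoint maps. Let $e,e'$ be the standard basis of $F_1$, and define
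\[F_2=\Span(y_1^\ell e-e',\ y_1^\ell e'+\iota e),\qquad A_2=D\oplus(D_1^*\cap D^\perp)\oplus F_2.\]
The three $A_i$ are Lagrangians of $B$, and $A_2\cap A_0=A_2\cap A_1=D$.

Choose an $R$-isomorphism $\phi_2:A_2\to A_1$ that equals $\psi^{-1}$ on $D$, and put $\phi_3=\phi_2^{-1}y_1^{-1}:A_0\to A_2$. By \eqref{eq:compl}, for $\phi\in\{\phi_2,\phi_3\}$ the source of $\phi$ is $\phi^{-1}D\oplus D$ and its target is $D\oplus\phi D$. The three spaces $\phi^{-1}D,D,\phi D$ are independent, and the only nonzero pairing among them is a perfect one between the first and the last. Apply Lemma~\ref{le:moments} to $\phi^{-1}D$ with $\ell=2$, $\beta_1=0$ and $\beta_2(x,x')=\langle x,\phi^2x'\rangle$, and then apply Witt's theorem. After conjugating $y_2,y_3$ in $\Omega$, we obtain
\[y_2|_{A_2}=\phi_2,\qquad y_3|_{A_0}=\phi_3.\]

Let $g_i\in I(V_0)$ be induced by $y_i$. Then $\rk(y_i-g_i\oplus1)=O(m)$. Conjugating any $y_i$ by an element of $\Omega(V_0)$ conjugates $g_i$ and leaves the triangle intact.

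The triangle has one free parameter. For $s\in L^\times$, consider the isometry that acts as $s^{-1}$ on $\phi_2D$, as $s$ on $\phi_2^{-1}D$, and trivially on the orthogonal complement of their sum. It lies in $\Omega$, since $D$ has even rank. Conjugating $y_2$ by it gives an element $y_2(s)$ that equals $s^{-1}\phi_2$ on $A_2$ and still induces $g_2$. In the same way we get $y_3(s)\in y_3^\Omega$ that equals $s\phi_3$ on $A_0$ and induces $g_3$.

\subsection{Errors in the unipotent radical}

\begin{lemma}\label{le:radical}
There is $s\in L^\times$ such that $y_1U(A_1)\,y_2(s)\,U(A_1)\subseteq y_1^\Omega y_2^\Omega$.
\end{lemma}

\begin{proof}
Write $A=A_1$, $y=y_1$, $g=g_1$ and $\rho=\rho_4(g)-1$, so that $\rho\gg m$. Fix $u\in U(A)$. For $h=(h_1,h_2)\in U(D_1)\times U(D)$ we have
\[h_1yh_1^{-1}\cdot(uh_2)y_2(s)(uh_2)^{-1}=y\,\Psi(h)\,y_2(s)u^{-1},\]
where
\[\Psi(h)=(y^{-1}h_1y)\,h_1^{-1}\,u\,h_2\,\big(y_2(s)h_2y_2(s)^{-1}\big)^{-1}\in U(A).\]
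We shall choose $s$, independently of $u$, so that $\Psi$ is onto.
\smallskip

\textit{Step 1: the linear part.} Let $\xi\in y^{-1}D_1\wedge V_0$ and $\eta\in D'\wedge V_0$ be the images modulo $Z(A)$ of $y^{-1}h_1y$ and $y_2(s)h_2y_2(s)^{-1}$. Write $y(a\wedge v)=ya\wedge gv$ and $\Theta(a\wedge v)=\psi a\wedge g_2^{-1}v$. Modulo $Z(A)$, the element $\Psi(h)$ is the image of $u$ plus
\[\Phi_s(\xi,\eta)=\xi-y\xi-\eta+s\Theta\eta.\]
This map is $L$-linear. The map $\Phi_0$ is onto, because $D'$ contains the first vector of every chain $(a_j)$ or $(b_j)$. Using a right inverse of $\Phi_0$, write $\Phi_s=\Phi_0(1+sS)$ with $S$ linear over $L$. For all but $O(n)$ values of $s$, the map $1+sS$ is invertible. Then $\Phi_s$ is onto and $\ker\Phi_s=\operatorname{adj}(1+sS)\ker\Phi_0$. We only consider such $s$.
\smallskip

\textit{Step 2: the quadratic part.} Fix a target $u'\in U(A)$. The set $X=\Psi^{-1}(u'Z(A))$ is a coset of the group $H=\{h:\Phi_s(\xi,\eta)=0\}$. Fix a nontrivial additive character $\chi$ of $F$. For an $F$-linear functional $\lambda$ on $Z(A)$, let $m_\lambda$ be the mean of $\chi(\lambda(u'^{-1}\Psi(h)))$ over $X$. By Fourier inversion, it suffices to prove that $\sum_{\lambda\neq0}|m_\lambda|<1$.

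Encode $\lambda$ by the sesquilinear form $T$ on $A$ with $\lambda(ca\wedge b)=\Tr(cT(a,b))$ for $c\in K$. Averaging over $Z(D_1)\times Z(D)$ shows that $m_\lambda=0$ unless
\begin{align}
T(ya,yb)&=T(a,b)&&(a,b\in y^{-1}D_1),\label{eq:T1}\\
T(s\psi a,s\psi b)&=T(a,b)&&(a,b\in D').\label{eq:T2}
\end{align}
Let $\mathcal L$ be the space of such $\lambda$. By \eqref{eq:T1} we have $T(a^\nu_0,a^{\nu'}_0)=T(a^\nu_3,a^{\nu'}_3)$, so \eqref{eq:T2} gives
\begin{equation}\label{eq:T3}
T(\psi a^\nu_0,\psi a^{\nu'}_0)=T(\psi a^\nu_3,\psi a^{\nu'}_3)
\end{equation}
for all $\nu,\nu'$. Here we apply both equations to arbitrary $R$-multiples of the two arguments, which lets us cancel $s\neq0$; thus \eqref{eq:T3} also holds for such multiples.

Let $h'\in H$ have coordinates $(\xi',\eta')$. Reordering factors gives
\[\Psi(hh')=\Psi(h)\,\zeta(h')\,[\xi'-y\xi',\ s\Theta\eta-y\xi],\]
with $\zeta(h')\in Z(A)$ independent of $h$. Expanding $|m_\lambda|^2$ therefore gives $|m_\lambda|\leq q^{-\rk B_\lambda/2}$, where $B_\lambda$ is the $F$-bilinear form on $\ker\Phi_s$ defined by
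\begin{equation}\label{eq:B}
B_\lambda\big((\xi',\eta'),(\xi,\eta)\big)=\lambda[\xi'-y\xi',\ s\Theta\eta-y\xi].
\end{equation}

Extend scalars from $F$ to $k$. Each $L$-space splits into components indexed by $\sigma\in\mathbb Z/m$, on which $s$ acts as $s^{q^\sigma}$. So $T$ splits into blocks $T^{\sigma\tau}$ with values in $K\otimes k$, and $B_\lambda$ splits into blocks $B^{\sigma\tau}$. Equations \eqref{eq:T1}--\eqref{eq:B} hold block by block. In the block $(\sigma,\tau)$ they involve $s$ only through $(x,x')=(s^{q^\sigma},s^{q^\tau})$. With the kernels parametrized by adjugates as in Step 1, they make sense for every $(x,x')\in k^2$. Call $(x,x')$ \textit{bad} for $(\sigma,\tau)$ if some nonzero sesquilinear $T^{\sigma\tau}$ satisfies \eqref{eq:T1}--\eqref{eq:T3} and gives $\rk B^{\sigma\tau}<\rho$.
\smallskip

\textit{Step 3: $(0,0)$ is not bad.} We drop $\sigma,\tau$ from the notation, and suppose that $T$ satisfies \eqref{eq:T1}--\eqref{eq:T3} with $\rk B<\rho$. Now \eqref{eq:T2} says that $T$ vanishes on $D'\times D'$.

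Take two chains $a_j=a^\nu_j$ and $a'_j=a^{\nu'}_j$. By \eqref{eq:T1}, $T(a_i,a'_j)=t_{j-i}$ depends only on $j-i$, and $t_0=t_{\pm3}=0$. For every $v$, the kernel of $\Phi_0$ contains the pair
\[\xi=a_0\wedge v+a_1\wedge gv+a_2\wedge g^2v,\qquad\eta=a_0\wedge v-a_3\wedge g^3v.\]
Evaluate $B$ on this pair and the analogous pair for $a'$ and $w$. By \eqref{eq:comm}, the result is
\[\iota\Tr\big\langle(t_2g^2+t_1g-t_{-1}g^{-1}-t_{-2}g^{-2})w,\ v\big\rangle.\]
This has rank at least $\rho$ unless $t_{\pm1}=t_{\pm2}=0$. So $t_j=0$ for $|j|\leq3$, and in Case 1 we conclude that $T=0$.

In Case 2, any five consecutive vectors $y^ja'_0$ span their chain, so $T$ vanishes on $M\times M$. It also vanishes on pairs of $b$'s, which lie in $D'$. For any $b=b^\mu$ and $a=a^\nu$ we have $T(b_i,a_j)=0$ for $i\in\{0,1\}$ and $j\in\{0,3\}$. With \eqref{eq:T1}, this gives $T(b_1,a_j)=0$ for $j\in\{0,1,3,4\}$. It remains to treat $T(b^\mu_1,a^\nu_2)$. For $\nu\geq7$ it vanishes because $a^\nu_2\in D'$. For $\nu\leq6$, equation \eqref{eq:T3} gives
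\[T(b^\mu_1,a^\nu_2)=T(\psi a^\mu_0,\psi a^\nu_0)=T(a^\mu_0+a^\mu_1,a^\nu_0+a^\nu_1)=0.\]
Thus $T(b_1,M)=0$, and $T(b_0,M)=0$ by \eqref{eq:T1}. The same argument works with the variables exchanged, so $T=0$.
\smallskip

\textit{Step 4: the choice of $s$.} The bad set is the projection of a closed subset of $k^2\times\mathbb P^N$ with $N=O(1)$, cut out by \eqref{eq:T1}--\eqref{eq:T3} and by minors of degree $O(n^2)$. So it is closed, has degree $n^{O(1)}$ by B\'ezout's theorem, and misses the origin. It therefore lies on a curve $P(x,x')=0$ with $\deg P=n^{O(1)}$ and $P(0,0)\neq0$.

If $(x,x')=(s^{q^\sigma},s^{q^\tau})$, then one coordinate is the $q^j$-th power of the other for some $0\leq j\leq m/2$. The resulting polynomial in one variable has nonzero constant term, so it has at most $n^{O(1)}q^{m/2}$ roots. In total we exclude at most $m^2n^{O(1)}q^{m/2}$ values of $s$, which is less than $q^m-1$ by \eqref{eq:m}. Fix one of the remaining values. Then, for $\lambda\in\mathcal L$,
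\begin{equation}\label{eq:block}
T^{\sigma\tau}\neq0\quad\Longrightarrow\quad\rk B^{\sigma\tau}\geq\rho.
\end{equation}

\textit{Step 5: counting functionals.} The blocks $T^{\sigma\tau}$ with a given difference $\tau-\sigma$ are Galois conjugate, and each block takes $q^{O(m)}$ possible values. Let $0\neq\lambda\in\mathcal L$, and suppose that $T^{0,1}=\ldots=T^{0,e}=0$ for some $e\geq0$. Take the least $j>e$ with $T^{0,j}\neq0$. The blocks of $B_\lambda$ in rows $0,\ldots,e$ and columns $j,\ldots,j+e$ form a block triangular matrix, so \eqref{eq:block} gives $\rk B_\lambda\geq(e+1)\rho$.

By taking differences, we see that a functional in $\mathcal L$ with $\rk B_\lambda<(e+1)\rho/2$ is determined by $T^{0,1},\ldots,T^{0,e}$. Grouping the functionals by $e=\lfloor2\rk B_\lambda/\rho\rfloor$, we get
\[\sum_{\lambda\neq0}|m_\lambda|\leq\sum_{e\geq1}q^{O(me)-e\rho/4}<1,\]
because $\rho\gg m$.
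\end{proof}

\subsection{Undoing the reduction}

\begin{proposition}\label{pr:absorb}
If $x\in g_1^{\Omega(V_0)}g_2^{\Omega(V_0)}g_3^{\Omega(V_0)}$ and $w\in\Omega(V_0)$ is a Siegel element of size $m$, then $xw\oplus1\in y_1^\Omega y_2^\Omega y_3^\Omega$.
\end{proposition}

\begin{proof}
Conjugate the $y_i$ by $\Omega(V_0)$ so that $x=g_1g_2g_3$, and then choose $s$ by Lemma~\ref{le:radical}. Write $g_3wg_3^{-1}=1+\sum_{i=1}^mv_i\wedge v_i'$.

Let $\pi_0,\pi_1$ be the two projections of $F_0\oplus F_1$, and put $\omega(f,f')=\langle f,\pi_1f'\rangle$ on $F_2$. The two defining $R$-lines of $F_2$ are isotropic and dual for $\omega$. Choose $K$-bases $(p_i)$ and $(p'_i)$ of them with $\omega(p_i,p'_j)=\delta_{ij}$; then $\omega(p'_j,p_i)=-\iota\delta_{ij}$. Define $J:F_2\to V_0$ by $Jp_i=v_i$ and $Jp'_i=v'_i$. For $v\in V_0$, define $f_v\in F_2$ by $\omega(f,f_v)=\langle Jf,v\rangle$ for all $f\in F_2$. Solving for $f_v$ in these bases gives $v-Jf_v=g_3wg_3^{-1}v$.

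For $i=0,1$, let $u_i$ fix $D_1\oplus D_1^*\oplus F_i$ pointwise, and put
\[u_if=f+Jf\quad(f\in F_2),\qquad u_0v=v+\pi_0f_v,\quad u_1v=v-\pi_1f_v\quad(v\in V_0).\]
Since $JF_2$ is totally singular, these are isometries, and $u_i\in U(A_i)$. The element $u_1^{-1}u_0$ fixes $A_2$ pointwise and sends $v\in V_0$ to $v+f_v-Jf_v$. So it induces $g_3wg_3^{-1}$ on $A_2^\perp/A_2$.

By Lemma~\ref{le:radical}, the set $y_1^\Omega y_2^\Omega y_3^\Omega$ contains
\[y_1U(A_1)y_2(s)u_1^{-1}\cdot u_0y_3(s)u_0^{-1}=U(A_0)\cdot y_1y_2(s)(u_1^{-1}u_0)y_3(s)u_0^{-1}.\]
This coset consists of all the isometries that fix $A_0$ pointwise and induce $g_1g_2g_3w$ on $V_0$. One of them is $xw\oplus1$.
\end{proof}

\begin{lemma}\label{le:1to0}
A solution for Reduction~\ref{re:1} implies Theorem~\ref{th:main2}.
\end{lemma}

\begin{proof}
Let $m$ be the largest multiple of $1680$ below $\varepsilon n/C$, for a large absolute constant $C$. Perform the passage from $(y_i)$ to $(g_i)$ a total of $N_0$ times in succession, with $N_0$ as in Lemma~\ref{le:siegel}. Each passage changes the dimension and every $c_{\lambda,j}$ by $O(m)$. So \eqref{eq:m} holds throughout, and the final triple, on a space $V'$, has $\frac\varepsilon2$-admissible type.

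Reduction~\ref{re:1} gives conjugates of the final triple whose product $x$ has $\rk(x-1)\leq m/4$. At the cost of adding $O(1)$ to this rank, we may take the conjugating elements in $\Omega(V')$. Proposition~\ref{pr:absorb} with $w=1$, applied $N_0$ times, shows that $x\oplus1\in\Omega$, so $x\in\Omega(V')$. By Lemma~\ref{le:siegel}, $x^{-1}=w_1\cdots w_{N_0}$ with each $w_j$ a Siegel element of size $m$. Undo the passages one at a time, using $w_j$ at the $j$-th step. We obtain $1\in y_1^\Omega y_2^\Omega y_3^\Omega$.
\end{proof}

\section{Reduction II: no forms}\label{se:re2}

\begin{reduction}\label{re:2}
Let $\delta>0$, and let $n$ be large in terms of $\delta$. For $g_1,g_2,g_3\in\GL_n(q)$ of admissible type, find conjugates with $\rk(g_1'g_2'g_3'-1)\leq\delta n$.
\end{reduction}

\begin{lemma}\label{le:2to1}
A solution for Reduction~\ref{re:2} gives one for Reduction~\ref{re:1}.
\end{lemma}

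\begin{proof}
We may assume that $K$ is a field. Call an isometry \textit{doubled} if its space is the direct sum of two invariant totally singular subspaces that are isomorphic as $K[t]$-modules. We claim that every $g\in I(V)$ is within rank $o(n)$ of the orthogonal sum of a doubled isometry and an identity of dimension at most $2$.

If the polar form has a radical, a change of bounded rank makes $g$ preserve a complement to it, and we work there. Let $\pi^j$ be an elementary divisor of $g$, and let $f$ be the least common multiple of $\pi^j$ and its dual polynomial. Suppose that $\pi^j$ occurs $\gg(\deg f)^2$ times. Lemma~\ref{le:singular} gives a module decomposition $V=M\oplus M'$, with $M$ totally singular and free over $K[t]/f$ of rank $\gg\deg f$. The submodule $M'^\perp$ is dual to $M$, hence isomorphic to it. By the same lemma, $M'^\perp=M_2\oplus M_2'$ with $M_2\cong K[t]/f$ totally singular. Then $M_1=M\cap M_2'^\perp$ is dual to $M_2$, so $M_1\oplus M_2$ is a doubled orthogonal summand.

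Remove such summands for as long as possible. For every $e$, the remaining isometry has $c_1\leq n/e+O_e(1)$, so it has $c_1=o(n)$.

Keep the name $g$ for this remainder, fix $\eta>0$, and suppose that its dimension $n'$ is at least $\eta n$. Choose $\ell\to\infty$ with $\ell c_1(g)=o(n)$, so that $\rho_{2\ell}(g)\geq n'/2$. Lemma~\ref{le:moments} gives a hyperbolic subspace $E$ such that $E,gE,\ldots,g^\ell E$ are mutually orthogonal and fill a proportion of the space that is bounded below by an absolute constant. By Witt's theorem, there is an isometry within rank $O(\dim E)=o(n)$ of $1$ that fixes $gE,\ldots,g^\ell E$ pointwise and sends $g^{\ell+1}e$ to $e$ for all $e\in E$. After multiplication by it, $g$ permutes these $\ell+1$ spaces cyclically and is doubled on their sum. On the orthogonal complement we still have $c_1=o(n)$.

After $O_\eta(1)$ repetitions the remainder has dimension below $\eta n$, and we replace it by the identity, which is doubled up to dimension $2$. Since $\eta$ was arbitrary, the claim follows.

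Apply the claim to $g_1,g_2,g_3$. After conjugation, the three doubled isometries preserve the same pair $N,N^*$ of totally singular subspaces. Let $h_i$ be their restrictions to $N$. Twice the type of $(h_i)$ is within $o(n)$ of the type of $(g_i)$, so the type of $(h_i)$ is admissible. Apply Reduction~\ref{re:2} in $\GL(N)\leq I(V)$.
\end{proof}

\section{Reduction III: passing to the algebraic closure}\label{se:re3}

\begin{reduction}\label{re:3}
Let $\delta>0$. For $g_1,g_2,g_3\in\GL_n(k)$ of admissible type, find $n'=O_\delta(1)$ and $h_i\in\GL_{n'}(k)$ with $h_1h_2h_3=1$ and
\begin{equation}\label{eq:close}
\left|\frac{c_{\lambda,j}(h_i)}{n'}-\frac{c_{\lambda,j}(g_i)}{n}\right|\leq\delta\qquad\text{for all }i,\lambda,j.
\end{equation}
\end{reduction}

\begin{lemma}\label{le:3to2}
A solution for Reduction~\ref{re:3} gives one for Reduction~\ref{re:2}.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $\delta$. The $\lambda$ with $c_{\lambda,1}(g_i)>\delta n$ for some $i$ form a Galois-stable set of bounded size. They generate an extension $F'$ of $F$ of bounded degree.

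Take the $h_i$ from Reduction~\ref{re:3}. Consider the triples in $\GL_{n'}(k)$ with product $1$, with the same $c_{\lambda,j}$ as the $h_i$ at these eigenvalues, and with $c_{\lambda,1}\leq2\delta n'$ at all others. They form a nonempty constructible set over $F'$ of bounded complexity. By elimination theory, it has a point over an extension of bounded degree. This point and all its Galois conjugates over $F$ satisfy \eqref{eq:close} with $2\delta$. So does its restriction of scalars to $F$, whose dimension is bounded.

Take as many copies of the last triple as fit into dimension $n$, and pad with identities. For $n$ large we get a triple in $\GL_n(F)$ with product $1$ whose numbers $c_{\lambda,j}$ are within $3\delta n$ of those of the $g_i$. By Proposition~\ref{pr:rank}, some conjugates satisfy $\rk(g'_1g'_2g'_3-1)\leq9\delta n$.
\end{proof}

\section{Solutions in the reduced case}\label{se:sol}

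Fix $P\geq1$. For $\beta=(n;c^1,c^2,c^3)$ with $n>0$, put $\pi(\beta)=(c^i_a/n)_{i\leq3,\,1\leq a\leq P}$.

\begin{lemma}\label{le:hull}
If $\alpha$ is an admissible type, then $\pi(\alpha)$ lies in the closed convex hull of $\pi(\mathcal R)$.
\end{lemma}

\begin{proof}
Call $\gamma=(j;b^1,b^2,b^3)\in\mathcal Z$ \textit{valid} if $\gamma\cdot\beta\geq0$ for all $\beta\in\mathcal R$. Validity is $W$-invariant and implies $j\geq0$. It is preserved when a negative $b^i_a$ is replaced by $0$, because any part of $\beta$ can be exchanged with a zero part outside the support of $\gamma$.

If the lemma fails, a rational separating hyperplane gives a valid $\gamma$ with $\gamma\cdot\alpha<0$. Apply the same element of $W$ to both, so that $\alpha$ is a type with $d(\alpha)\leq0$. Among all valid $\gamma$ with $\gamma\cdot\alpha<0$, choose one with $j$ minimal. We may take the $b^i$ nonnegative and decreasing, since this does not increase $\gamma\cdot\alpha$.

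If $d(\gamma)>0$, then $r\gamma\cdot\alpha=\gamma\cdot\alpha+d(\gamma)d(\alpha)<0$, contrary to minimality. If $d(\gamma)\leq0$, then $\gamma\cdot\alpha\geq n(j-b^1_1-b^2_1-b^3_1)\geq0$, again a contradiction.
\end{proof}

\begin{proposition}\label{pr:sol}
There is a solution for Reduction~\ref{re:3}.
\end{proposition}

\begin{proof}
Let $\alpha=(n;c^1,c^2,c^3)$ be the type of $(g_i)$. Take $P=\lceil1/\delta\rceil$, take $\eta>0$ small in terms of $P$, and put $\Lambda=\lceil1/\eta\rceil$. By Lemma~\ref{le:hull} and compactness, there is a list of vectors in $\mathcal R$, with repetitions allowed, whose sum $\beta$ has first entry $O_\delta(1)$ and satisfies $\|\pi(\beta)-\pi(\alpha)\|_\infty\leq\eta$.

Each nonzero $c^i_a$ with $a\leq P$ is one of the numbers $c_{\lambda,j}(g_i)$. We break ties so that, for each $\lambda$, the values $j=1,2,\ldots$ appear in order. Put $\lambda_{ia}=\lambda$, and call these the \textit{main} eigenvalues. All the other $c_{\lambda,j}(g_i)$ are at most $\delta n$.

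For every vector in the list and every $l\leq\Lambda$, build a \textit{piece} by Proposition~\ref{pr:katz} with these main eigenvalues. Choose all the other eigenvalues, across all pieces, to be distinct from each other and from the main ones. This is possible because $c^i_0=1$, so the determinant relation only constrains the product $\lambda_{10}\lambda_{20}\lambda_{30}$. By Proposition~\ref{pr:katz}(b), there is no nonzero homomorphism between distinct pieces. Let $X_l$ be the direct sum of the pieces with index $l$, and let $(x_1,x_2,x_3)$ be the resulting triple on $X=X_1\oplus\ldots\oplus X_\Lambda$.
\smallskip

\textit{Adjusting the Jordan forms.} Fix $i$ and a main eigenvalue $\lambda$, with indices $a_1<\ldots<a_t$. Let $b_1,\ldots,b_t$ be the corresponding parts of $\beta$. The generalized $\lambda$-eigenspace of $x_i$ in $X_l$ has a flag, lowered by $x_i-\lambda$, with quotients of dimensions $b_1,\ldots,b_t$. Split these flags. Let $N$ map the $e$-th summand in $X_l$ to the $(e-1)$-th summand in $X_{l-1}$ by a rectangular identity matrix. On the generalized eigenspace, for all but finitely many $\theta\in k$ and all $j\leq t$,
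\[(\Lambda-j)\sum_{e>j}\min(b_{e-j},\ldots,b_e)=\rk N^j\leq\rk(x_i-\lambda+\theta N)^j\leq\Lambda\sum_{e>j}b_e.\]
The numbers $b_e/\dim X_l$ are within $\eta$ of the decreasing sequence $c^i_{a_e}/n$. So both bounds, divided by $\dim X$, equal $\sum_{e>j}c^i_{a_e}/n+O(P\eta)$.

Add such a term $\theta N$ to $x_i$ for every main eigenvalue, and call the result $h_i$. Every other eigenvalue has multiplicity at most $\eta\dim X$, so the $h_i$ satisfy \eqref{eq:close}. They are block upper triangular, with the pieces on the diagonal.
\smallskip

\textit{Restoring the product.} Suppose that $h_1h_2h_3-1$ is supported at distance at least $e\geq1$ above the block diagonal. Conjugate $h_i$ by $1+\xi_i$, with $\xi_i$ supported at distance exactly $e$. The blocks of the product at distance $e$ change by
\[(1-x_1)\xi_1+x_1(1-x_2)\xi_2+x_1x_2(1-x_3)\xi_3,\]
where the $x_i$ act by conjugation. A functional on one of these blocks that vanishes on all such expressions is invariant under $x_1$ and $x_2$. Through the trace pairing it is a homomorphism between two distinct pieces, so it is zero. We can therefore clear distance $e$, and by induction reach $h_1h_2h_3=1$.
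\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:main2}]
Combine Proposition~\ref{pr:sol} with Lemmas~\ref{le:3to2}, \ref{le:2to1} and~\ref{le:1to0}.
\end{proof}

\end{document}
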